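\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Minimal Surfaces for Hitchin Representations]
{Generic Finiteness of Minimal Surfaces for Hitchin Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a generic Hitchin representation has only finitely many
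equivariant minimal surfaces, and that their number is odd. This holds in
every genus and for every split real simple group of rank at most $403$, in
particular for $\PSL_n(\BR)$ with $n\le 404$ and for all the exceptional
groups. It also holds for products of three Fuchsian representations. For
these groups Labourie's map is proper and has degree one. The main step is
an area bound, linear in the genus, for closed minimal surfaces in quotients
of higher rank symmetric spaces by Borel Anosov groups.
\end{abstract}

\maketitle

\section{Introduction}

Labourie proved in [L2] that every Hitchin representation has an equivariant
minimal surface in the symmetric space, and he conjectured that the surface
is unique. This is true in rank two, by work of Schoen, Loftin and Labourie
[Sc], [Lo], [L3]. In higher rank it is false. Markovi\'c found
counterexamples for products of three Fuchsian representations [Ma], see
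also [MSS], and Sagman and Smillie found them for all split groups of rank
at least three [SS]. This leaves the question of whether the number of
minimal surfaces is at least finite. In this paper we answer it for generic
representations, in all ranks up to $403$. As far as we know, generic
finiteness was not known for any Hitchin component of rank greater than two.

Let $S$ be a closed oriented surface of genus $g\ge2$, with Teichm\"uller
space $\T$. Let $G$ be an adjoint split real semisimple group, $X$ its
symmetric space, and $\Hit$ the Hitchin component of conjugacy classes of
representations $\pi_1(S)\to G$. For $c\in\T$ and $\rho\in\Hit$ there is a
unique $\rho$-equivariant harmonic map $(\widetilde S,c)\to X$. We denote
its energy by $E_\rho(c)$. A \emph{minimal surface for $\rho$} is such a map
which is also conformal. So the minimal surfaces correspond to the critical
points of $E_\rho$. The pairs $(c,\rho)$ with $c$ critical form a space
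$\M$, and the projection $\Lambda:\M\to\Hit$ is \emph{Labourie's map}.

Generic finiteness for the Plateau problem is proved by showing that the
solutions form a manifold, that its projection to the boundary data has
index zero, and that the fibers are compact. See B\"ohme, Tomi and Tromba
[BT], [TT], and Coskunuzer [Cos] for hyperbolic space. For $\Lambda$ the
first two facts follow from Hitchin's work, and the difficulty is
compactness. The function $E_\rho$ is proper, but this does not prevent it
from having critical points of arbitrarily large energy. So one needs an
area bound for all minimal surfaces, stable or not. In negative curvature
the bound follows from the Gauss--Bonnet formula, as in [U]. In higher rank
that formula only says that a minimal surface of large area is close to a
flat at most of its points. Our first theorem supplies the bound.

\smallskip
\textbf{Theorem A:} Let $G$ be a connected simple Lie group with finite
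center and real rank between $1$ and $403$, or a product of at most three
such groups of real rank one. Let $\Gamma$ be a torsion free word hyperbolic
group, and let $\rho_0:\Gamma\to G$ be Borel Anosov. Then there are a
constant $C$ and a neighborhood $U$ of $\rho_0$ such that, for $\rho\in U$,
every closed oriented branched minimal surface $\Sigma$ in
$\rho(\Gamma)\backslash X$ satisfies $\Area(\Sigma)\le -C\chi(\Sigma)$.
\smallskip

In the next two theorems, $G$ is an adjoint split real simple group of rank
at most $403$, or $G=\PSL_2(\BR)^3$. The genus $g\ge2$ is arbitrary.

\smallskip
\textbf{Theorem B:} The map $\Lambda:\M\to\Hit$ is proper and, for a
suitable orientation of $\M$, has degree one. For every $\rho\in\Hit$, the
minimal surfaces for $\rho$ form a compact set with finitely many
components, and their areas take finitely many values.

\smallskip
\textbf{Theorem C:} There is an open dense subset of $\Hit$, with complement
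of measure zero, whose elements $\rho$ have only finitely many minimal
surfaces. These are nondegenerate critical points of $E_\rho$, and
$\sum(-1)^{\ind}=1$, where $\ind$ is the Morse index. In particular, their
number is odd.
\smallskip

The proof of Theorem A goes as follows. The orbit of a word geodesic moves
in the directions of a single Weyl chamber. If the chamber lies within an
angle $\theta$ of a fixed vector, this yields an equivariant map $F:X\to X$
which factors through a Gromov hyperbolic space, and whose large scale
Lipschitz constant $L$ is as close to $1/\cos\theta$ as we like. On a flat,
such a map has rank at most one at large scale. Hence the vector field
pointing from $F(x)$ to $x$ has average divergence at least about $2-L$
along every flat plane. If $\theta<\pi/3$, a closed minimal surface therefore
cannot be close to a flat at most of its points. The restriction on the rank
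is used only to obtain $\theta<\pi/3$. We do not prove Theorems B and C for
all ranks; Section 6 describes what remains true in general.

Section 2 collects the results that we quote and estimates the angle of a
Weyl chamber. Section 3 describes the manifold $\M$. We prove Theorem A in
Section 4, and Theorems B and C in Section 5. Section 6 contains some
remarks on the hypotheses.

\section{Preliminaries}

Let $G$ be a connected semisimple Lie group with finite center and no
compact factors. Let $(X,d)$ be its symmetric space, with base point $o$.
Let $\fa^+\subset\fa$ be a closed Weyl chamber and $\mu:G\to\fa^+$ the
Cartan projection, so that $\|\mu(a)\|=d(o,ao)$. Since $X$ is a Hadamard
manifold, the maps $\exp_x^{-1}:X\to T_xX$ are $1$-Lipschitz. The function
$\frac12d(\cdot,y)^2$ has gradient $-\exp_x^{-1}y$ at $x$, and its Hessian
is at least the metric. If a plane $\sigma\subset T_xX$ has sectional
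curvature $\sec(\sigma)=0$, then $\exp_x$ maps it isometrically onto a
totally geodesic flat.

Let $\Gamma$ be a word hyperbolic group with word length $|\cdot|$. A
representation $\rho:\Gamma\to G$ is \emph{Borel Anosov} if, for every
simple root $\alpha$, the quantity $\alpha(\mu(\rho\gamma))$ grows at least
linearly in $|\gamma|$.

\begin{lem}\label{anosov}
\textup{[KLP1] [KLP2] (Anosov representations)}
Let $\rho_0$ be Borel Anosov. There are a constant $C_0$ and a neighborhood
$U_0\subset\Hom(\Gamma,G)$ of $\rho_0$ such that, for every $\rho\in U_0$,
\begin{enumerate}
\item[(a)] $|\gamma|\le C_0(\|\mu(\rho\gamma)\|+1)$ for all $\gamma$;
\item[(b)] $\|\mu(\rho(\gamma\gamma'))-\mu(\rho\gamma)-\mu(\rho\gamma')\|
\le C_0$ whenever $|\gamma\gamma'|=|\gamma|+|\gamma'|$.
\end{enumerate}
\end{lem}

This is the Morse property of Kapovich, Leeb and Porti. The orbit of a long
word geodesic is a quasigeodesic which stays near the diamond spanned by its
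endpoints. The diamond is the intersection of two opposite Weyl cones in a
flat, so the $\fa^+$-valued distance is additive through each of its points.
The local-to-global principle of [KLP2] involves only finitely many elements
of $\Gamma$, and so it gives the same constants for all $\rho$ near
$\rho_0$. Hitchin representations are Borel Anosov by [L1], [FG] and [GW].

\begin{lem}\label{harmonic}
\textup{[Cor] [H] [L2] [Sl] [W] (Harmonic maps)}
Let $G$ be adjoint and split. Then $\Hit$ is a real analytic manifold
diffeomorphic to a Euclidean space, and $(c,\rho)\mapsto E_\rho(c)$ is real
analytic. Identify $T^*_c\T$ with the space $Q(c)$ of holomorphic quadratic
differentials. Then $dE_\rho(c)$ is a fixed nonzero multiple of the Hopf
differential of the harmonic map. For each $c$, the map $\Hit\to Q(c)$ given
by the Hopf differential is a submersion.
\end{lem}

The last statement holds because, in Hitchin's coordinates on $\Hit$, the
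Hopf differential is a surjective linear map.

\begin{defn}
For $\rho:\Gamma\to G$, let $L(\rho)$ be the infimum of $\|w\|$ over all
$w\in\fa$ such that
$\|\mu(\rho\gamma)\|-\langle w,\mu(\rho\gamma)\rangle$ is bounded above on
$\Gamma$.
\end{defn}

\begin{lem}\label{chamber}
If $G$ is as in Theorem A, then $L(\rho)<2$ for every $\rho$.
\end{lem}

\begin{proof}
Regard the simple roots $\alpha_i$ as vectors in $\fa$. Let
$\omega_i\in\fa^+$ be the unit vector orthogonal to all $\alpha_k$ with
$k\ne i$. Define $w$ by $\langle w,\omega_i\rangle=1$ for all $i$. Any
$v\in\fa^+$ has the form $\sum t_i\omega_i$ with $t_i\ge0$, and so
$\|v\|\le\sum t_i=\langle w,v\rangle$. It is therefore enough to show that
$\|w\|^2<4$. For a product of at most three groups of rank one, the
$\omega_i$ are orthonormal and $\|w\|^2\le3$.

Let $G$ be simple. Its Dynkin diagram is a tree, which we root at the vertex
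$1$. Let $j\ne1$ have parent $i$, and let $J$ consist of $j$ and its
descendants. Let $v_j$ be the orthogonal projection of $\omega_j$ to the
span of $\{\alpha_k:k\in J\}$. Then $v_j\perp\omega_k$ for $k\notin J$.
Moreover $\omega_j-v_j$ is orthogonal to $\alpha_k$ for every $k\ne i$,
because $i$ is the only vertex outside $J$ which is adjacent to $J$. Hence
$$v_j=\omega_j-r_j\omega_i,\qquad
r_j=\langle\omega_i,\omega_j\rangle\in(0,1).$$
If $j'\ne1$ is not in $J$, then neither is its parent, and so
$v_{j'}\perp v_j$. Thus $\omega_1$ and the $v_j$ form an orthogonal basis.
Since $\langle w,v_j\rangle=1-r_j$ and $\|v_j\|^2=1-r_j^2$, we get
\begin{equation}\label{wnorm}
\|w\|^2=1+\sum_{j\ne1}\frac{1-r_j}{1+r_j}\le1+\frac14\log\kappa,
\qquad\text{where }\kappa=\prod_{j\ne1}r_j^{-2}.
\end{equation}
Here we used $\frac{1-r}{1+r}=\tanh(\frac12\log\frac1r)\le\frac12\log\frac1r$.

The $\omega_i$ are proportional to the fundamental weights, which are listed
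in [Bo]. In type $A_m$, the edge $(k,k+1)$ has
$r^2=\frac{k(m-k)}{(k+1)(m+1-k)}$. In types $B_m$, $C_m$ and $BC_m$ it has
$r^2=\frac{k}{k+1}$. The latter formula also holds in type $D_m$ for
$k\le m-3$, and there the two remaining edges have $r^2=\frac{m-2}{m}$.
Together with the exceptional types, this gives
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccc}
 & A_m & B_m,C_m,BC_m & D_m & E_6 & E_7 & E_8 & F_4 & G_2\\ \hline
\kappa & m^2 & m & \frac{m^2}{m-2} & \frac{16}{3} & \frac72 &
\frac{32}{15} & 2 & \frac43
\end{array}$$
If $m\le403$, then $\kappa\le403^2<e^{12}$, and \eqref{wnorm} gives
$\|w\|^2<4$.
\end{proof}

\section{The Space of Minimal Surfaces}

In this section $G$ is any adjoint split group. The two results below are
essentially in [L2], and we prove them in the form that we need. Choose
global coordinates $\T\cong\BR^{6g-6}$, and put $\Phi(c,\rho)=dE_\rho(c)$.
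Then $\M=\Phi^{-1}(0)$.

\begin{thm}\label{manifold}
$\M$ is a closed submanifold of $\T\times\Hit$ of dimension $\dim\Hit$. The
derivative of $\Lambda$ at $(c,\rho)$ is an isomorphism if and only if $c$
is a nondegenerate critical point of $E_\rho$. We can orient $\M$ so that
the sign of this isomorphism is $(-1)^{\ind(c)}$.
\end{thm}

\begin{proof}
By Lemma \ref{harmonic}, $D_\rho\Phi$ is onto. So $0$ is a regular value of
$\Phi$, which gives the first statement. The tangent space of $\M$ is
$\{(u,v):Hu+D_\rho\Phi(v)=0\}$, where $H$ is the Hessian of $E_\rho$ at $c$.
Hence $\ker D\Lambda=\ker H$, and the second statement follows because the
dimensions are equal. Finally, the map
$(c,\rho)\mapsto(\Phi(c,\rho),\rho)$ has Jacobian $\det H$ and restricts to
$\Lambda$ on $\M$. So if we orient $\M$ as a regular level set of $\Phi$,
the sign of $D\Lambda$ is the sign of $\det H$.
\end{proof}

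\begin{lem}\label{energy}
For every compact set $\mathcal K\subset\Hit$ and every $A>0$, the set
$\{(c,\rho)\in\T\times\mathcal K:E_\rho(c)\le A\}$ is compact.
\end{lem}

\begin{proof}
Fix a hyperbolic structure $Y\in\T$. By Lemma \ref{anosov}(a) there is $a>0$
such that, for $\rho\in\mathcal K$, the translation length of $\rho(\gamma)$
is at least $a\,\ell_Y(\gamma)$. By compactness of the space of projective
measured laminations, there is $a'>0$ such that
$\ell_Y(\gamma)^2\ge a'\Ext_Y(\gamma)$ for all simple closed curves. Here
$\Ext$ denotes extremal length.

Let $h$ be the harmonic map for $(c,\rho)$, and let $g_c$ be a metric in the
class $c$. The conformal metric $|dh|^2g_c$ has area $2E_\rho(c)$, and $h$
does not increase its lengths. So if $E_\rho(c)\le A$, then
$$\Ext_c(\gamma)\ge\frac{a^2\ell_Y(\gamma)^2}{2A}
\ge\frac{a^2a'}{2A}\Ext_Y(\gamma).$$
By Kerckhoff's formula [K], the Teichm\"uller distance from $c$ to $Y$ is
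$\frac12\log\sup_\gamma(\Ext_Y(\gamma)/\Ext_c(\gamma))$. So $c$ lies in a
fixed compact ball. The set in question is closed, and the lemma follows.
\end{proof}

\section{The Area Bound}

In this section $G$ is any group as in Section 2, $\Gamma$ is torsion free
and word hyperbolic, and $\rho_0$ is Borel Anosov with $L(\rho_0)<2$. Fix a
number $L$ with
$$L(\rho_0)<L<2.$$
By Lemma \ref{anosov}(a), every $\rho\in U_0$ gives a free and properly
discontinuous action on $X$. We first construct equivariant maps in both
directions between $X$ and a hyperbolic graph.

\begin{lem}\label{graph}
There are a Gromov hyperbolic metric graph $Z$ with vertex set $\Gamma$, on
which $\Gamma$ acts by isometries, a constant $b$, and a neighborhood
$U\subset U_0$ of $\rho_0$ with the following properties. For each
$\rho\in U$, the map $\gamma\mapsto\rho(\gamma)o$ extends to an equivariant
$1$-Lipschitz map $f:Z\to X$, and
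$$d_Z(1,\gamma)\le L\,d(o,\rho(\gamma)o)+b\qquad\text{for all }\gamma.$$
\end{lem}

\begin{proof}
Choose $w$ and $C_1\ge0$ such that $\|w\|<L$ and
$\|\mu(\rho_0\gamma)\|\le\langle w,\mu(\rho_0\gamma)\rangle+C_1$ for all
$\gamma$. Put $C_2=C_1+1+\|w\|(1+C_0)$, and choose an integer $m$ such that
$\|w\|+C_0C_2/m\le L$.

Let $Z$ be the Cayley graph for the generators $s$ with $0<|s|\le m$, where
an edge labelled $s$ has length $\|\mu(\rho_0s)\|+1$. It is a geodesic space
quasi-isometric to $\Gamma$, so it is hyperbolic. Choose $U$ so that
$\|\mu(\rho s)-\mu(\rho_0s)\|\le1$ for all these $s$ and all $\rho\in U$.
Mapping the edges to geodesics at constant speed gives the map $f$.

Cut a geodesic word for $\gamma$ into pieces $s_1,\dots,s_n$ of length at
most $m$, where $n\le|\gamma|/m+1$. Applying Lemma \ref{anosov}(b)
repeatedly, we find
\begin{align*}
d_Z(1,\gamma)&\le\sum_i\bigl(\|\mu(\rho_0s_i)\|+1\bigr)
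\le\sum_i\langle w,\mu(\rho s_i)\rangle+n(C_1+1+\|w\|)\\
&\le\langle w,\mu(\rho\gamma)\rangle+nC_2.
\end{align*}
By Lemma \ref{anosov}(a), $n\le C_0(\|\mu(\rho\gamma)\|+1)/m+1$. The
inequality follows from the choice of $m$, with $b=C_2(1+C_0/m)$.
\end{proof}

Fix $\delta$ so that any four points of $Z$ satisfy
\begin{equation}\label{four}
\begin{split}
d_Z(z_1,z_2)+d_Z(z_3,z_4)\le2\delta+\max\{&d_Z(z_1,z_3)+d_Z(z_2,z_4),\\
&d_Z(z_1,z_4)+d_Z(z_2,z_3)\}.
\end{split}
\end{equation}
The next lemma is an equivariant form of the coarse injectivity of
hyperbolic spaces; compare [La]. What matters is that the multiplicative
constant is still $L$.

\begin{lem}\label{projection}
Put $c_0=4\delta+5+2L$. For each $\rho\in U$ there is an equivariant Borel
map $P:X\to Z$ such that $d_Z(Px,Px')\le L\,d(x,x')+c_0$ for all $x,x'$.
\end{lem}

\begin{proof}
For $x\in X$ and $z\in Z$, let
$$\varphi_x(z)=\sup_{\gamma\in\Gamma}
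\bigl(d_Z(z,\gamma)-L\,d(x,\rho(\gamma)o)\bigr).$$
This is finite by Lemma \ref{graph}, and it is at least $-L\,d(x,o)$. Also
$|\varphi_x-\varphi_{x'}|\le L\,d(x,x')$. Let $m_x=\inf\varphi_x$, and call
$p\in Z$ a \emph{center} of $x$ if $\varphi_x(p)\le m_x+1$. We show that a
center satisfies
\begin{equation}\label{cone}
\varphi_x(z)\ge m_x+d_Z(p,z)-4\delta-4\qquad\text{for all }z\in Z.
\end{equation}
This is clear if $d_Z(p,z)\le2\delta+3$. Otherwise let $q$ lie on a geodesic
from $p$ to $z$, at distance $2\delta+3$ from $p$. Choose $\gamma$ such that
$d_Z(q,\gamma)-r\ge m_x-1$, where $r=L\,d(x,\rho(\gamma)o)$. Since
$d_Z(p,\gamma)-r\le m_x+1$, we have
$$d_Z(q,\gamma)+d_Z(p,z)\ge d_Z(p,\gamma)+d_Z(q,z)+2\delta+1.$$
So \eqref{four} forces
$d_Z(q,\gamma)+d_Z(p,z)\le d_Z(z,\gamma)+d_Z(p,q)+2\delta$. Subtracting $r$
gives \eqref{cone}.

Now let $p$ and $p'$ be centers of $x$ and $x'$. By \eqref{cone},
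$$m_x+d_Z(p,p')-4\delta-4\le\varphi_x(p')\le m_{x'}+1+L\,d(x,x').$$
Adding the same inequality with $x$ and $x'$ exchanged, we get
$d_Z(p,p')\le L\,d(x,x')+4\delta+5$.

Divide a Borel fundamental domain of $\rho(\Gamma)$ into countably many
Borel sets of diameter at most $1$. On each of them let $P$ be constant,
equal to a center of one of its points, and extend $P$ equivariantly. The
notion of center is equivariant, so every $Px$ is a center of a point within
distance $1$ of $x$. The lemma follows.
\end{proof}

Harmonic maps of large energy into a hyperbolic surface are nearly of rank
one [W], [Mi]. We need a coarse statement of the same kind for maps from the
Euclidean plane to $Z$. Fix a smooth radial function $\beta\ge0$ on $\BR^2$,
supported in the unit disk, with integral $1$. Put
$\beta_R(v)=R^{-2}\beta(v/R)$.

\begin{lem}\label{rankone}
For each $\eps>0$ there is $R_0$ with the following property. Let
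$p:\BR^2\to Z$ be a Borel map with $d_Z(p(v),p(v'))\le L|v-v'|+c_0$, and let
$\psi:Z\to\BR^2$ be $1$-Lipschitz. Then for $R\ge R_0$,
$$-\int_{\BR^2}\langle\nabla\beta_R,\psi\circ p\rangle\,dv\le L+\eps.$$
\end{lem}

\begin{proof}
Suppose that the inequality fails for some $p_j$, $\psi_j$ and
$R_j\to\infty$. Put
$$u_j(v)=R_j^{-1}\bigl(\psi_j(p_j(R_jv))-\psi_j(p_j(0))\bigr).$$
Then $u_j(0)=0$ and $|u_j(v)-u_j(v')|\le L|v-v'|+c_0/R_j$. So a subsequence
converges locally uniformly to an $L$-Lipschitz map $u:\BR^2\to\BR^2$, and
\begin{equation}\label{contra}
\int\beta\,\dv u=-\lim_j\int\langle\nabla\beta,u_j\rangle\ge L+\eps.
\end{equation}

We claim that for every Euclidean triangle $\Delta$, the images of its three
sides under $u$ have a common point. Take a geodesic triangle in $Z$ whose
vertices are the images under $p_j$ of the vertices of $R_j\Delta$. There is
a point $z_j$ whose distance to each of its sides is bounded in terms of
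$\delta$. Divide a side of $R_j\Delta$ into $O(R_j)$ segments of length at
most $1$, and join the images of consecutive division points by geodesics.
This gives a path of length $O(R_j)$ which stays within $L+c_0$ of the image
of the side. In a hyperbolic space, a geodesic lies within distance
$O(\log(2+\ell))$ of any path of length $\ell$ with the same endpoints
[BH, III.H.1.6]. Hence $z_j$ is within $O(\log R_j)$ of the image under
$p_j$ of each side of $R_j\Delta$. Applying $\psi_j$, rescaling and passing
to the limit proves the claim.

Suppose that $u$ has an invertible derivative at some point. Then the images
of the sides of a small equilateral triangle centered there are, after
rescaling, close to the sides of a fixed nondegenerate triangle. So they
have no common point, contrary to the claim. Therefore $Du$ has rank at most
one almost everywhere. The trace of a matrix of rank one is at most its
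operator norm. So $\dv u\le L$ almost everywhere, which contradicts
\eqref{contra}.
\end{proof}

We can now prove the area bound. It rests on a first variation inequality
which is close to the convexity of the trace norm energy used in [BMS].

\begin{thm}\label{area}
There is a constant $C$ such that, for every $\rho\in U$, every closed
oriented branched minimal surface $\Sigma$ in $\rho(\Gamma)\backslash X$
satisfies $\Area(\Sigma)\le-C\chi(\Sigma)$.
\end{thm}

\begin{proof}
Put $\eps=(2-L)/5$. Fix $R\ge R_0$ so large that
$(L+c_0)\|\nabla\beta_R\|_{L^1}\le\eps$. This is possible because
$\|\nabla\beta_R\|_{L^1}=O(1/R)$. All constants below are independent of
$\rho\in U$ and of $\Sigma$. The map $F=f\circ P:X\to X$ commutes with
$\rho(\Gamma)$, and
\begin{equation}\label{Flip}
d(Fx,Fy)\le L\,d(x,y)+c_0.
\end{equation}

Let $\eta(x,y)\ge0$ be a smooth $G$-invariant function on $X\times X$ which
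vanishes for $d(x,y)\ge1$ and satisfies $\int_X\eta(x,y)\,dy=1$. Let
$\mathrm{Gr}$ be the bundle of tangent $2$-planes of $X$. For a plane
$\sigma\subset T_xX$, define
\begin{align*}
k(\sigma,y)&=\int_\sigma\beta_R(v)\,\eta(\exp_xv,y)\,dv,\\
V(\sigma)&=-\int_Xk(\sigma,y)\exp_x^{-1}(Fy)\,dy\ \in T_xX.
\end{align*}
The function $k\ge0$ is smooth and $G$-invariant on $\mathrm{Gr}\times X$.
It vanishes for $d(x,y)\ge R+1$, and $\int_Xk(\sigma,y)\,dy=1$. Since $G$
acts cocompactly on its support, its derivatives of each order are bounded.
The map $V$ is smooth and $\rho(\Gamma)$-equivariant.

Put $b_x(y)=\exp_x^{-1}(Fy)-\exp_x^{-1}(Fx)$. By \eqref{Flip}, and because
$\exp_x^{-1}$ is $1$-Lipschitz,
\begin{equation}\label{bbound}
|b_x(y)|\le L(R+1)+c_0\qquad\text{for }d(x,y)\le R+1.
\end{equation}
Let $e=(e_1,e_2)$ be an orthonormal basis of $\sigma$. Let $D_ik(\sigma,y)$
be the derivative of $k$ as $\sigma$ is moved by parallel transport in the
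direction $e_i$, with $y$ fixed. Define
$$\Theta(x,e)=\sum_{i=1}^2\int_X
D_ik(\sigma,y)\,\langle b_x(y),e_i\rangle\,dy.$$
We proceed in three steps.

\medskip
\textbf{Claim 1:} If $\sec(\sigma)=0$, then $\Theta(x,e)\le L+2\eps$.

\smallskip
In this case $\exp_x\sigma$ is a totally geodesic flat. Transporting
$\sigma$ in the direction $e_i$ gives the tangent plane $\sigma_t$ of the
same flat at $\exp_x(te_i)$, and
$k(\sigma_t,y)=\int_\sigma\beta_R(v-te_i)\,\eta(\exp_xv,y)\,dv$. Therefore
$$\Theta(x,e)=-\int_\sigma\Bigl\langle\nabla\beta_R(v),
\int_X\eta(\exp_xv,y)\,b_x(y)\,dy\Bigr\rangle\,dv.$$
By \eqref{Flip}, the inner integral differs from $b_x(\exp_xv)$ by at most
$L+c_0$. By the choice of $R$, replacing it by $b_x(\exp_xv)$ changes
$\Theta$ by at most $\eps$. Up to an additive constant, the component of
$b_x(\exp_xv)$ in $\sigma$ is $\psi(p(v))$, where
$$p=P\circ\exp_x|_\sigma,\qquad
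\psi=\mathrm{pr}_\sigma\circ\exp_x^{-1}\circ f.$$
These maps satisfy the hypotheses of Lemma \ref{rankone}, and the claim
follows.

\medskip
\textbf{Claim 2:} There is a constant $C_3$ such that
$\Theta(x,e)\le L+3\eps+C_3|\sec(\sigma)|$ for all $x$ and $e$.

\smallskip
By \eqref{bbound} and the bounds on the derivatives of $k$, there is a
constant $B$ such that $|\Theta|\le B$ and, for each $x$, the function
$\Theta(x,\cdot)$ is $B$-Lipschitz on the compact space of orthonormal pairs
at $x$. By compactness and homogeneity, there is $s_0>0$ such that every
pair with $|\sec|\le s_0$ lies within $\eps/B$ of a pair at the same point
with $\sec=0$. For such pairs $\Theta\le L+3\eps$ by Claim 1. For all other
pairs $\Theta\le B|\sec|/s_0$. So we can take $C_3=B/s_0$.

\medskip
Evaluating $V$ on the tangent planes of $\Sigma$ gives, by equivariance, a
vector field along $\Sigma$ away from the branch points. We denote it by $V$
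again. It is smooth, and it is bounded because $\Sigma$ is compact and $F$
is locally bounded. Let $K$ be the Gauss curvature of $\Sigma$ and $\II$ its
second fundamental form.

\medskip
\textbf{Claim 3:} There is a constant $C_4>0$ such that
$\dv_\Sigma V\ge\eps+C_4K$.

\smallskip
We work in a local lift to $X$, at a point $x$ with tangent plane $\sigma$
and orthonormal basis $e$. Write $e_i(k)$ for the derivative of
$k(T\Sigma,y)$ along $\Sigma$. Differentiating under the integral gives
\begin{align*}
\dv_\Sigma V={}&\int_Xk(\sigma,y)\,
\operatorname{tr}_\sigma\operatorname{Hess}
\bigl(\tfrac12d(\cdot,Fy)^2\bigr)\,dy\\
&-\sum_{i=1}^2\int_Xe_i(k)\,\langle\exp_x^{-1}(Fy),e_i\rangle\,dy.
\end{align*}
The first term is at least $2$. Since $\int_Xe_i(k)\,dy=0$, we may replace
$\exp_x^{-1}(Fy)$ by $b_x(y)$ in the second term. Thus the distance from $x$
to $Fx$, which we do not control, plays no role.

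The derivative of the tangent plane in the direction $e_i$ is the sum of
parallel transport and a vertical part given by $\II(e_i,\cdot)$. So
$e_i(k)-D_ik$ is bounded by a constant times $|\II|$, and it vanishes for
$d(x,y)>R+1$. By \eqref{bbound} and Claim 2, there is a constant $C_5$ with
\begin{align*}
\dv_\Sigma V&\ge2-\Theta(x,e)-C_5|\II|\\
&\ge2-L-4\eps-C_3|\sec(\sigma)|-\frac{C_5^2}{4\eps}|\II|^2.
\end{align*}
We have $2-L-4\eps=\eps$. Since $\Sigma$ is minimal, the Gauss equation
reads $-K=|\sec(\sigma)|+\frac12|\II|^2$. This proves the claim.

\medskip
By minimality, $\dv_\Sigma V$ is the divergence of the tangential part of
$V$. Integrate Claim 3 over the complement of small disks around the branch
points. As the disks shrink, the boundary terms tend to zero, because $V$ is
bounded. Hence $\eps\Area(\Sigma)\le-C_4\int_\Sigma K$. If $N\ge0$ is the
total order of branching, the Gauss--Bonnet formula for branched surfaces
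[ET] gives $\int_\Sigma K=2\pi(\chi(\Sigma)+N)$. The theorem follows with
$C=2\pi C_4/\eps$.
\end{proof}

Theorem \ref{area} and Lemma \ref{chamber} together prove Theorem A.

\section{Generic Finiteness}

Now let $G$ be an adjoint split real simple group of rank at most $403$, or
let $G=\PSL_2(\BR)^3$.

\begin{thm}\label{proper}
The map $\Lambda:\M\to\Hit$ is proper.
\end{thm}

\begin{proof}
Let $\mathcal K\subset\Hit$ be compact. A point $(c,\rho)\in\M$ gives a
nonconstant conformal harmonic map $S\to\rho(\pi_1S)\backslash X$, that is,
a closed branched minimal surface of genus $g$. Its area is $E_\rho(c)$.
Cover $\mathcal K$ by the images of finitely many neighborhoods given by
Theorem A. We obtain a constant $A$ such that $E_\rho(c)\le A$ on
$\Lambda^{-1}(\mathcal K)$. This set is closed, so it is compact by Lemma
\ref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Sard's theorem, the critical values of $\Lambda$ have measure zero. They
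form a closed set, because $\Lambda$ is proper. So the regular values form
an open dense set of full measure.

Let $\rho$ be a regular value. By Theorem \ref{manifold}, all critical
points of $E_\rho$ are nondegenerate, and hence isolated. By Theorem
\ref{proper} they form a compact set. So there are finitely many of them.

By Lemma \ref{energy}, $E_\rho$ is then a proper nonnegative Morse function
on $\T$. Thus $\T$ has the homotopy type of a finite complex with one cell
of dimension $\ind(c)$ for each critical point $c$. Since $\T$ is
contractible, $\sum_c(-1)^{\ind(c)}=1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Properness is Theorem \ref{proper}. By Theorem \ref{manifold}, the degree is
$\sum_c(-1)^{\ind(c)}$ at any regular value, and this is $1$ by Theorem C.
For an arbitrary $\rho$, the critical set of $E_\rho$ is compact, and it is
real analytic by Lemma \ref{harmonic}. A compact real analytic set has
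finitely many components, and any two points of a component are joined in it
by a piecewise smooth path. The function $E_\rho$ is constant along such a
path, so it takes finitely many values on its critical set.
\end{proof}

\section{Concluding Remarks}

\subsection{Rank:}
The rank enters only through Lemma \ref{chamber}, and the number $403$ is
the integer part of $e^6$. The table in that lemma shows that in types $B$,
$C$ and $D$ all three theorems hold up to rank $160000$. In arbitrary rank,
Theorem \ref{area} applies near every $\rho_0$ with $L(\rho_0)<2$. So
$\Lambda$ is proper over a neighborhood of such a representation, and
Theorem C holds in that neighborhood. This includes the Fuchsian
representations, which have $L=1$. We do not know whether $\Lambda$ is
proper over the whole Hitchin component of $\PSL_n(\BR)$ for every $n$.

\subsection{Exceptional representations:}
By Theorem B, a representation with infinitely many minimal surfaces must
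have a compact family of them, of positive dimension and constant area. Our
argument does not exclude such families at the critical values of $\Lambda$.
So finiteness for every Hitchin representation remains open.

\subsection{Other minimal surfaces:}
The proof of Theorem \ref{area} uses neither stability nor
incompressibility of $\Sigma$, and it does not use the positivity of Hitchin
representations. For example, it applies to closed minimal surfaces of every
genus in the quotients by torsion free Borel Anosov subgroups of
$\PSL_n(\mathbb C)$ with $n\le404$.

\end{document}
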